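\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[A sharp Koecher principle]{Polyharmonic Maass forms of higher rank\\ and a sharp Koecher principle}
\author{Claude}
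\date{Autonomous unpublished manuscript}

\begin{abstract}
Polyharmonic modular forms on the upper half plane can grow exponentially at the cusp. We prove that this never happens on an irreducible bounded symmetric domain of rank at least two. More generally, a real analytic modular form on such a domain has moderate growth as soon as one cubic equation holds on the characteristic variety of its differential equations. No growth is assumed in advance. For Siegel modular forms the equation is $x^3=0$, and this condition is optimal: the principle fails for every nilpotent orbit with a Jordan block of size at least four.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The elliptic modular function $j(z)=q^{-1}+744+\cdots$ is holomorphic and modular, and it grows exponentially at the cusp. A holomorphic Siegel modular form of degree $n\geq2$ cannot behave in this way. Its growth condition follows from the other axioms, by the principle of G\"otzky and Koecher \cite{Ko}. In this paper we ask for which systems of differential equations, beyond the Cauchy--Riemann equations, this principle holds.

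In one variable the situation is well understood. Let $H_k^r$ be the space of functions of weight $k$ for $\mathrm{SL}_2(\Z)$ which are killed by the $r$-th power of the hyperbolic Laplacian $\Delta_k$ and have moderate growth. Lagarias--Rhoades \cite{LR} described it by cusp forms and Taylor coefficients of Eisenstein series. If exponential growth is allowed, one gets an infinite-dimensional space $H_k^{r,!}$, for which Matsusaka \cite{M} found a basis by means of Maass--Poincar\'e series. The larger space contains the preimages of cusp forms under the $\xi$-operator, such as Ono's form attached to the discriminant function \cite{O}.

We now pass to higher rank. Let $G$ be a connected simple Lie group with finite center and $K$ a maximal compact subgroup, such that $X=G/K$ is a bounded symmetric domain of rank $n$. We write $o\in X$ for the base point, and
\[
\fg=\fk\oplus\fp,\qquad \fp_\C=\fp^+\oplus\fp^-
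\]
for the usual decompositions. The Killing form $\la\ ,\ \ra$ identifies $\fg_\C$ with its dual. The \emph{cube} of $x=x^++x^-\in\fp_\C$ is
\[
x^{[3]}:=\tfrac12\,[[x^+,x^-],\,x^+-x^-]\in\fp_\C .
\]
For $\fg=\mathfrak{sp}_{2n}(\R)$ it is the cube of the $2n\times 2n$ matrix $x$.

Let $\Gamma\subset G$ be a lattice. Modular forms on $X$, scalar or vector valued, correspond to right $K$-finite functions $f\in C^\infty(\Gamma\backslash G)$. We say that $f$ has moderate growth if $|f(g)|\leq Ce^{C\,\mathrm{dist}(go,o)}$ for some $C$. For any smooth right $K$-finite function $f$ on $G$, let $I_f\subset U(\fg_\C)$ be the left ideal of operators which kill all right $K$-translates of $f$. The \emph{characteristic variety} $\Ch(f)$ is the set of common zeros of the principal symbols of the elements of $I_f$. It is a $K$-stable algebraic cone in $\fp_\C$, also known as the associated variety of the $(\fg,K)$-module generated by $f$ (see \cite{V}). The function $f$ is finite under the center $Z(\fg)$ of $U(\fg_\C)$ exactly when $\Ch(f)$ consists of nilpotent elements. Our main result is the following.

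\begin{thm}\label{Main1}
Let $n\geq2$, and let $f\in C^\infty(\Gamma\backslash G)$ be right $K$-finite. If $x^{[3]}=0$ for all $x\in\Ch(f)$, then $f$ has moderate growth and is an automorphic form.
\end{thm}

The counterpart of $\Delta_k$ in higher rank is the matrix valued Laplacian of Maass \cite{Ma} and Hua (see \cite{JK}). For $A\in\fk_\C$, the quadratic form $x\mapsto\la[x^+,x^-],A\ra$ is an element of $\fp^+\otimes\fp^-$. Let $\Delta_A$ be its image in $U(\fg_\C)$. Fix a character $\chi$ of $\fk_\C$. We call $f$ \emph{polyharmonic of depth $r$} if
\begin{align}\label{poly}
(\Delta_{A_1}-\chi(A_1))\cdots(\Delta_{A_r}-\chi(A_r))f=0\qquad\text{for all }A_1,\dots,A_r\in\fk_\C .
\end{align}
For $G=\mathrm{SL}_2(\R)$, weight $k$ and $\chi=0$, this is the equation $\Delta_k^rf=0$.

\begin{cor}\label{Cor}
Let $n\geq2$. The polyharmonic functions on $\Gamma\backslash G$ of given $K$-type and depth all have moderate growth, and they form a finite-dimensional space.
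\end{cor}

Thus the analogues of $H_k^{r,!}$ and $H_k^r$ coincide in higher rank. For congruence subgroups of linear groups, Franke's theorem \cite{F} then expresses all these functions by cusp forms and Laurent coefficients of Eisenstein series, as in \cite{LR}.

The equations (\ref{poly}) are quadratic on the level of symbols, so Theorem \ref{Main1} goes further than the corollary needs. On the Siegel upper half space it goes as far as possible.

\begin{thm}\label{Main2}
Let $n\geq2$, let $G$ be the metaplectic double cover of $\mathrm{Sp}_{2n}(\R)$, and let $\mathcal{O}\subset\mathfrak{sp}_{2n}(\C)$ be a nilpotent orbit. The following are equivalent.
\begin{enumerate}
\item For every lattice $\Gamma\subset G$, every right $K$-finite $f\in C^\infty(\Gamma\backslash G)$ with $\Ch(f)\subset\overline{\mathcal{O}}$ has moderate growth.
\item The elements of $\mathcal{O}$ have no Jordan block of size larger than $3$.
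\end{enumerate}
Moreover, the least value of $\dim\Ch(f)$, over all $K$-finite and $Z(\fg)$-finite $f$ on such quotients which do not have moderate growth, is $3n-2$.
\end{thm}

\begin{rmk*}
We prove optimality only for the symplectic group. We do not classify the forms of non-moderate growth whose existence is asserted in Theorem \ref{Main2}.
\end{rmk*}

Miatello--Wallach \cite{MW} conjectured that moderate growth is automatic for irreducible lattices in higher rank, and proved it for quotients of products of hyperbolic spaces. Miller--Trinh \cite{MT} treated $\mathrm{SL}_3(\Z)$ under an a priori exponential bound, and the conjecture is still recorded as open in \cite[Section 7.3]{DM}. By Theorem \ref{Main2}, some restriction on the differential equations is needed on the metaplectic group. Narita \cite{N} obtained Koecher principles for forms generating quaternionic discrete series. The harmonic Siegel--Maass forms of Bringmann--Raum--Richter \cite{BRR} carry a growth condition, and the harmonic weak Siegel--Maass forms of Westerholt-Raum \cite{WR} are allowed to have singularities.

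The proofs in \cite{MW,MT,N} rest on Fourier expansions. We use none. Instead we show that a solution inside a horoball is controlled by its values outside. This is in the spirit of the pseudoconcavity method of Andreotti--Grauert \cite{AnG}, and of the Levi form of an overdetermined system \cite{SKK}. Our characteristic varieties are singular and our Levi form is degenerate, so we use a rescaling argument which reduces the problem to a statement on tangent cones.

Section \ref{s2} contains this statement and the facts we need on holomorphic continuation. Section \ref{s3} proves the estimate for horoballs. Theorems \ref{Main1} and \ref{Main2} are proved in Sections \ref{s4} and \ref{s5}, and Section \ref{s6} gives examples.

\section{Characteristic varieties and holomorphic continuation}\label{s2}

Let $G_\C$ be the adjoint group of $\fg_\C$, and $K_\C$ its connected subgroup with Lie algebra $\fk_\C$. A bar denotes conjugation with respect to $\fg$. For $A\in\fg_\C$ we write $A=A_\fk+A_\fp$. We use freely the results of Kostant--Rallis \cite{KR} on $K_\C$-orbits in $\fp_\C$.

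\subsection{The cube}
Harish-Chandra's strongly orthogonal roots give commuting $\mathfrak{sl}_2$-triples $(e_j,h_j,\bar e_j)$, $1\leq j\leq n$, with $e_j\in\fp^+$. The elements $H_j=e_j+\bar e_j$ span a maximal abelian subspace $\fa\subset\fp$. In the coordinates $\sum x_jH_j$, the restricted roots are $\pm2x_i$, $\pm x_i\pm x_j$ and possibly $\pm x_i$. The cube is $K_\C$-equivariant, and
\begin{align}\label{cube}
\Bigl(\sum x_jH_j\Bigr)^{[3]}=\sum x_j^3H_j .
\end{align}
These two properties determine it, which shows that it is the matrix cube for $\mathfrak{sp}_{2n}(\R)$.

\begin{lmm}\label{nilp}
An element $x\in\fp_\C$ is nilpotent if and only if $x^{[3]}$ is nilpotent.
\end{lmm}

\begin{proof}
The closure of $K_\C x$ contains some $s\in\fa_\C$, and $x$ is nilpotent if and only if $s=0$. The closure of $K_\C x^{[3]}$ contains $s^{[3]}$. Now apply (\ref{cube}).
\end{proof}

\subsection{Tangent cones}
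Let $\mathcal{V}\subset\fp_\C$ be an algebraic set and $e\in\mathcal{V}$. The tangent cone $C_e(\mathcal{V})$ is the set of limits of sequences $x_m$ such that $e+t_mx_m\in\mathcal{V}$ for some nonzero $t_m\to0$. It is an algebraic cone \cite{W}. If $\mathcal{V}$ is $K_\C$-stable, then $C_e(\mathcal{V})$ is stable under translation by $[\fk_\C,e]$, as we see by applying $\exp(t_m\ad A)$ with $A\in\fk_\C$. We put
\[
\mathcal{N}:=\{x\in\fp_\C\mid x^{[3]}=0\},\qquad \fl_e:=\{w\in\fp_\C\mid [w,e]=[w,\bar e]=0\}.
\]

\begin{prp}\label{cone}
Let $n\geq2$ and $0\neq e\in\mathcal{N}$. Then $C_e(\mathcal{N})$ does not contain the subspace $(\C e+\fl_e)^\perp$ of $\fp_\C$.
\end{prp}

\begin{proof}
By Lemma \ref{nilp}, $e$ is nilpotent. The subalgebra generated by $e$ and $\bar e$ is stable under conjugation and under the Cartan involution $\theta$, so it is reductive in $\fg_\C$. Hence it contains an $\mathfrak{sl}_2$-triple $(e,h,e')$ with $h\in\fk_\C$ and $e'\in\fp_\C$. In this proof, weights are eigenvalues of $\ad h$. Let $V$ be the space of $x\in\fp_\C$ which have only negative weights and satisfy $\la e,x\ra=0$. Since $\fl_e$ has weight $0$, we have $V\subset(\C e+\fl_e)^\perp$. We assume that $V\subset C_e(\mathcal{N})$ and derive a contradiction.

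This assumption is invariant under conjugation of the triple by $K_\C$. So we may suppose that $(e,h,e')$ is the Cayley transform of a triple $(E,H,-\theta E)$ in $\fg$ (see \cite[Chapter 9]{CM}). The two triples span the same complex subalgebra. Write
\[
(e+x)^{[3]}=D_1(x)+D_2(x)+x^{[3]}
\]
with $D_1$ linear and $D_2$ quadratic. The map $D_1$ vanishes on $C_e(\mathcal{N})$. If $x\in V$ has only weights $\leq-2$, then the other two terms have only negative weights, so $(e+x)^{[3]}$ is nilpotent. By Lemma \ref{nilp},
\begin{align}\label{allnil}
e+x\text{ is nilpotent for every }x\in V\text{ with weights}\leq-2 .
\end{align}

We first show that $E$ is a root vector. Let $\fa_0$ be a maximal abelian subspace of the centralizer of the triple in $\fp$. Let $\fg'$ be the sum of the even eigenspaces of $\ad H$ in the centralizer of $\fa_0$, and put $\fg_1=[\fg',\fg']=\fk_1\oplus\fp_1$. The algebra $\fg'$ has real rank $n$, and its center meets $\fp$ in $\fa_0$. So $\fg_1$ has real rank $n-\dim\fa_0$. It contains the triple, and no nonzero element of $\fp_1$ centralizes the triple. Therefore the centralizer $\mathfrak{c}$ of $e'$ in $\fp_{1,\C}$ has only weights $\leq-2$.

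Since $\fp_{1,\C}=[\fk_{1,\C},e]\oplus\mathfrak{c}$, every element of $\fp_{1,\C}$ near $e$ is conjugate to some $e+x$ with $x\in\mathfrak{c}$. Here $\la e+x,e+x\ra=2\la e,x\ra$. By (\ref{allnil}), all isotropic vectors of $\fp_{1,\C}$ near $e$ are nilpotent. The codimension of the nilpotent cone equals the real rank, so $\dim\fa_0=n-1$. We may thus take $\fa=\fa_0\oplus\R H$. Then $E$ lies in the root space of a restricted root $\gamma$ with coroot $H$.

Up to the Weyl group, $\gamma$ is $x_1-x_2$, $x_2$ or $2x_1$. Put $\delta=2x_2$, $x_1-x_2$ or $x_2-x_1$, respectively. In each case $\gamma-\delta$ is not a root. So our triple and a triple $(E_\delta,H_\delta,-\theta E_\delta)$ for $\delta$ satisfy the Serre relations, and they generate a $\theta$-stable subalgebra $\mathfrak{s}\cong\mathfrak{sp}_4(\R)$.

In the first two cases $E$ is a short root vector of $\mathfrak{s}$. In the radical of a Siegel parabolic it is the matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, which a rotation turns into $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. Hence the triple is diagonal in a $\theta$-stable subalgebra $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, say $e=e_{(1)}+e_{(2)}$ and $e'=e'_{(1)}+e'_{(2)}$. The element $x=e'_{(1)}-e'_{(2)}$ lies in $V$ and has weight $-2$, and $e+x$ is semisimple and nonzero. This contradicts (\ref{allnil}).

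In the last case all weights on $\fg_\C$ lie in $[-2,2]$. As $D_1$ raises weights by $4$, its values have no component of weight $0$. It follows that the weight $0$ component of $D_2$ vanishes on $C_e(\mathcal{N})$. On $\mathfrak{s}_\C\cap\fp_\C$ the cube is the matrix cube, by (\ref{cube}). Write $\C^4=\C v_+\oplus\C v_-\oplus U$, where $ev_-=v_+$ and the triple kills $U$. The space $\mathfrak{s}_\C\cap\fp_\C$ contains a nonzero $x$ of weight $-1$, and $x\in V$. It maps $U$ onto $\C v_-$, and $v_+$ to a nonzero vector of $U$. So $D_2(x)=ex^2+xex+x^2e$ has weight $0$, and it acts on $U$ as $xex\neq0$. This is a contradiction.
\end{proof}

\subsection{Holomorphic continuation}
From here to the end of Section \ref{s4}, let $f$ be as in Theorem \ref{Main1}. Let $\tau$ be the dual of the representation of $K$ on the span of the right $K$-translates of $f$, with an invariant norm. Let $\mathcal{S}$ be the space of smooth functions $F$ on $G$ with values in $\tau$, such that $F(gk)=\tau(k)^{-1}F(g)$ and all components of $F$ are killed by $I_f$. We impose no invariance under $\Gamma$, so $\mathcal{S}$ is stable under left translation by $G$.

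By Lemma \ref{nilp}, $\Ch(f)$ consists of nilpotent elements of $\fp_\C$. The quadratic form $-\la x,\theta x\ra$ vanishes on it and is positive definite on $\fg$. By the Nullstellensatz, $I_f$ contains an elliptic operator. The solutions of an analytic elliptic equation on a ball extend holomorphically to a fixed complex neighborhood of the center, with a uniform estimate. This is analytic regularity \cite[Theorem 8.6.1]{H1} combined with Baire's theorem.

By left invariance there is a $\rho>0$ such that every $F\in\mathcal{S}$ extends holomorphically to
\[
\mathcal{M}:=\{ge^{iY}e^{iY'}\mid g\in G,\ Y\in\fp,\ Y'\in\fk,\ |Y|,|Y'|<\rho\}.
\]
Here $\mathcal{M}$ means the manifold of triples $(g,Y,Y')$, with the complex structure pulled back from $G_\C$. For small $\rho$, the tube
\[
\mathcal{T}:=\{ge^{iY}o\mid g\in G,\ Y\in\fp,\ |Y|<\rho\}
\]
is open in $G_\C/K_\C$, and a point of it determines $(g,Y)$ up to $K$ (see \cite{AkG}). We define $|F|$ on $\mathcal{T}$ by $|F|(ge^{iY}o):=|F(ge^{iY})|$. Since $F(me^{iY'})=e^{-i\tau(Y')}F(m)$, the norm of $F$ at a point of $\mathcal{M}$ is comparable to $|F|$ at its image in $\mathcal{T}$. After decreasing $\rho$, we have
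\begin{align}\label{ell}
|F|(ge^{iY}o)\leq C\sup\{|F|(x)\mid x\in X,\ \mathrm{dist}(x,go)\leq1\}\qquad(F\in\mathcal{S}).
\end{align}

If $\psi$ is a real $C^1$ function near a point $go\in\mathcal{T}$, where $g\in G_\C$, its \emph{covector at $g$} is the $\zeta\in\fp_\C$ with
\[
\frac{d}{ds}\psi(ge^{sv}o)\Big|_{s=0}=\re\la\zeta,v\ra\qquad(v\in\fp_\C).
\]

\begin{lmm}\label{Zerner}
Suppose that $\psi(go)=0$, and that the covector of $\psi$ at $g$ is nonzero and does not lie in $\Ch(f)$. Then there are a neighborhood $U$ of $go$, a compact set $Q\subset\{\psi<0\}$ and a constant $C$ such that $\sup_U|F|\leq C\sup_Q|F|$ for all $F\in\mathcal{S}$.
\end{lmm}

\begin{proof}
The pullback of $\{\psi=0\}$ to $\mathcal{M}$ is non-characteristic, at a point above $go$, for some operator in $I_f$. By Zerner's theorem \cite{Z}, \cite[Theorem 9.4.7]{H1}, holomorphic solutions extend across a non-characteristic $C^1$ boundary. The extension is obtained from the Cauchy--Kovalevskaya theorem, with data on a compact piece of a complex hyperplane inside $\{\psi<0\}$. This gives the estimate.
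\end{proof}

\section{A Hartogs theorem for horoballs}\label{s3}

Let $\xi\in\fp$ be a unit vector. Let $\fr$ be the orthogonal complement of $\xi$ in the sum of the non-negative eigenspaces of $\ad\xi$ on $\fg$, and let $R\subset G$ be the corresponding connected subgroup. The group $\exp(\R\xi)R$ normalizes $R$ and is transitive on $X$. The Busemann function $b=b_\xi$ is defined by $b(ue^{s\xi}o)=s$ for $u\in R$. It is $1$-Lipschitz, and its gradient at $o$ is $\xi$. The sets $\{b\geq-L\}$ are the horoballs in the direction $\xi$.

\begin{thm}\label{Hartogs}
For every $L>0$ there are a compact set $Q\subset\{x\in X\mid b(x)<-L\}$ and a constant $C$ such that
\[
|F|(o)\leq C\sup_Q|F|\qquad\text{for all }F\in\mathcal{S}.
\]
\end{thm}

\begin{proof}
Let $\Omega\subset\mathcal{T}$ be the open set of points which have a neighborhood $U$ such that $\sup_U|F|\leq C\sup_Q|F|$ on $\mathcal{S}$, for some $C$ and some compact $Q\subset\{b<-L\}$. Its complement $\Sigma$ is closed in $\mathcal{T}$ and $R$-invariant. We assume that $o\in\Sigma$, and we shall contradict Proposition \ref{cone}. Lemma \ref{Zerner} has the following consequence.
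\begin{itemize}
\item[(Z)] If a real $C^1$ function vanishes at $go\in\Sigma$ and is non-negative on $\Sigma$ near $go$, then its covector at $g$ lies in $\Ch(f)$.
\end{itemize}

\medskip
\noindent\emph{Step 1. A point of contact.}
For small $\varepsilon>0$ put
\[
\Psi(ge^{iY}o):=b(go)+\frac{|Y|^2}{2\varepsilon}.
\]
This function is $R$-invariant. By (\ref{ell}), we have $b(go)\geq-L-1$ on $\Sigma$. Hence $|Y|^2\leq2\varepsilon(L+1)$ on $\Sigma\cap\{\Psi\leq0\}$, and this set is nonempty and compact modulo $R$. So $\Psi$ attains a minimum on $\Sigma$. Translating by $\exp(\R\xi)R$, which only changes $L$ to another real number, we may assume that the minimum is attained at $g_0o$ with $g_0=e^{iY}$.

For $A\in\fp$, the curves $e^{sA}g_0o$ and $e^{i(Y+sA)}o$ have the tangent vectors $\cos(\ad Y)A$ and $i\frac{\sin\ad Y}{\ad Y}A$, after translation by $g_0^{-1}$. The derivatives of $\Psi$ along them are $\la\xi,A\ra$ and $\la Y,A\ra/\varepsilon$. So the covector of $\Psi$ at $g_0$ is
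\begin{align}\label{zeta}
\zeta=\cos(\ad Y)^{-1}\xi-iy,\qquad y:=Y/\varepsilon .
\end{align}
By (Z), $\zeta$ is a nonzero element of $\Ch(f)$. It is nilpotent, so $\la\zeta,\zeta\ra=0$. This gives $\la\xi,y\ra=0$ and $|y|=1+O(\varepsilon)$. Here and below, the constants in estimates involving $\varepsilon$ depend only on $\xi$.

Put $\fr':=\Ad(g_0)^{-1}\fr$ and $W:=\{v\in\fp_\C\mid\la\zeta,v\ra=0\}$. Since $\Psi$ is $R$-invariant, $\la\zeta,A\ra$ is purely imaginary for $A\in\fr'$. Let $J$ be the operator $\mathrm{sgn}(\ad\xi)$, which maps $\fp$ to $\fk$. For $u\in\fp_\C$ with $\la u,\xi\ra=0$ we put
\[
A(u):=\Ad(g_0)^{-1}(u+Ju),\qquad m(u):=|[u,\xi]|+|[u,y]| .
\]
If $u$ is real, then $A(u)\in\fr'$. We have $|Ju|=O(m(u))$ and $\Ad(g_0)^{-1}=\cos(\ad Y)-i\sin(\ad Y)$. Therefore
\begin{align}\label{Au}
A(u)_\fp=u+O(\varepsilon m(u)),\qquad A(u)_\fk=Ju+O(\varepsilon m(u)).
\end{align}
Since $\la\zeta,\xi\ra$ is close to $1$, every $w\in W$ is congruent modulo $\C\zeta$ to some $A(u)_\fp$. Write $u=u_1+iu_2$ with $u_1,u_2$ real. The numbers $\la\zeta,A(u_j)\ra$ are imaginary and $\la\zeta,A(u)\ra=0$, so both vanish. Thus
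\begin{align}\label{span}
w\equiv A(u_1)_\fp+iA(u_2)_\fp \pmod{\C\zeta},\qquad A(u_1)_\fp,\ A(u_2)_\fp\in W .
\end{align}

\medskip
\noindent\emph{Step 2. A plurisubharmonic function.}
The number $\la\zeta,A(y)\ra$ is close to $-i$. Hence $S:=A(y)/\la\zeta,A(y)\ra$ lies in $i\fr'$ and satisfies $\la\zeta,S\ra=1$. The map
\[
\kappa(t,z):=g_0e^{tS}e^zo\qquad(t\in\C,\ z\in W)
\]
gives holomorphic coordinates near $g_0o$. Imaginary translations of $t$ are realized by elements of $R$. So $\kappa$ takes values in $\mathcal{T}$, and lifts holomorphically to $\mathcal{M}$, as long as $\re t$ and $z$ are small. Moreover $\kappa^{-1}(\Sigma)$ is invariant under these translations, and
\[
\Psi(\kappa(t,z))-\Psi(g_0o)=\re t+O((\re t)^2+|z|^2).
\]
Thus there are $\eta,C_0>0$ such that $\kappa(t,z)\in\Sigma$ and $|\re t|\leq5\eta$ imply $\re t\geq-C_0|z|^2$ for small $z$. On a small ball where $C_0|z|^2\leq\eta$, we define
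\[
\varphi(z):=\max\bigl(\{-\eta\}\cup\{s\in[-5\eta,5\eta]\mid\kappa(-s,z)\in\Sigma\}\bigr).
\]
Then $\varphi$ is upper semicontinuous, $\varphi(0)=0$ and $-\eta\leq\varphi(z)\leq C_0|z|^2$.

We claim that $\varphi$ is plurisubharmonic. Otherwise there are an affine disc $z(\lambda)$, $|\lambda|\leq1$, and a polynomial $p$ such that $\varphi(z(\lambda))<\re p(\lambda)<2\eta$ for $|\lambda|=1$, while $c:=\varphi(z(0))-\re p(0)>0$. Then $|\re p+c|<4\eta$ on the disc. The analytic disc $\kappa(-p(\lambda)-c,z(\lambda))$ has its boundary in $\Omega$ and its center in $\Sigma$. But the maximum principle, applied to $F\in\mathcal{S}$ on this disc and on its small translates in the coordinates $(t,z)$, shows that the center lies in $\Omega$. This proves the claim.

A subharmonic function has a locally integrable gradient, so it is differentiable in the $L^1$ sense almost everywhere \cite[Section 6.1]{EG}. At such a point $z$, the sub-mean value inequality gives
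\[
\varphi(z')\leq\varphi(z)+d\varphi(z)(z'-z)+o(|z'-z|).
\]
So some $C^1$ function $\psi\geq\varphi$ touches $\varphi$ at $z$. Suppose also that $\varphi(z)>-\eta$, and put $t=-\varphi(z)$. The function $\re t'+\psi(z')$ of the coordinates $(t',z')$ is non-negative on $\Sigma$ and vanishes at $\kappa(t,z)\in\Sigma$. Let $\zeta_z$ be its covector at $g_0e^{tS}e^z$, and put $\nu_z:=\Ad(e^{tS}e^z)\zeta_z$. By (Z) we have $\zeta_z\in\Ch(f)$. Differentiation along the coordinates gives
\begin{align}\label{cov}
\la\nu_z,S\ra=1,\qquad \re\Bigl\la\zeta_z,\frac{\sinh\ad z}{\ad z}v\Bigr\ra=d\varphi(z)v\quad(v\in W).
\end{align}
The $R$-orbit of $\kappa(t,z)$ lies in $\Sigma$, so the derivative along this orbit vanishes:
\begin{align}\label{orb}
\re\la\nu_z,A\ra=0\qquad(A\in\fr').
\end{align}

\medskip
\noindent\emph{Step 3. Rescaling.}
The plurisubharmonic functions $\delta^{-2}\varphi(\delta z)$ are at most $C_0|z|^2$ and vanish at $0$. Along a sequence $\delta\to0$ they converge to a plurisubharmonic function $\varphi_0$ on $W$. We may assume that the functions and their gradients converge in $L^1_{\mathrm{loc}}$ and almost everywhere \cite[Theorems 3.2.12 and 3.2.13]{H2}. For almost every $z$ we then have $\varphi(\delta z)=O(\delta^2)$ and $d\varphi(\delta z)=\delta\,d\varphi_0(z)+o(\delta)$.

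The linear equations (\ref{cov}) determine $\zeta_{\delta z}$, and they give
\[
\zeta_{\delta z}=\zeta+\delta x(z)+o(\delta),\qquad \nu_{\delta z}=\zeta+\delta\bigl(x(z)+[z,\zeta]\bigr)+o(\delta),
\]
where $x(z)$ is a real linear function of $z$ and $d\varphi_0(z)$. Put $\mathcal{C}:=C_\zeta(\Ch(f))$. Using (\ref{cov}) and (\ref{orb}), we obtain for almost every $z$
\begin{align}\label{lim}
x(z)\in\mathcal{C},\qquad \re\la x(z),v\ra=d\varphi_0(z)v,\qquad \re\la x(z)+[z,\zeta],A\ra=0
\end{align}
for all $v\in W$ and $A\in\fr'$.

Since $\Ch(f)$ consists of isotropic vectors, we have $\mathcal{C}\subset W$. So $\varphi_0$ is constant along $\C\zeta$. If $A\in\fr'$ and $A_\fp\in W$, then (\ref{lim}) gives
\begin{align}\label{lin}
d\varphi_0(z)A_\fp=-\re\la z,[\zeta,A_\fk]\ra .
\end{align}
Let $W_0\subset W$ be the real span of $\C\zeta$ and of these vectors $A_\fp$. By (\ref{span}), $W=W_0+iW_0$. Let $B$ be the real Hessian of $\varphi_0$ in the sense of distributions. For $v\in W_0$, the form $B(v,\cdot)$ is constant by (\ref{lin}). Plurisubharmonicity says that
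\begin{align}\label{psh}
B(v,v)+B(iv,iv)\geq0 .
\end{align}
Hence $B$ is bounded below, that is, $\varphi_0+C|z|^2$ is convex for some $C$. By Alexandrov's theorem, $d\varphi_0$, and with it $x(z)$, is differentiable almost everywhere. From now on $B$ denotes the pointwise Hessian, which satisfies (\ref{psh}) almost everywhere.

\medskip
\noindent\emph{Step 4. The Levi form.}
Let $\mathcal{I}$ be the set of polynomials $q$ on $\fp_\C$ which are invariant under translation by $[\fk_\C,\zeta]$ and satisfy $q(x(z))=0$ almost everywhere. We claim that, if $\varepsilon$ was chosen small enough, then
\begin{align}\label{grad}
\nabla q(x(z))\in\C\zeta+\fl_\zeta\qquad\text{for every }q\in\mathcal{I}\text{ and almost every }z .
\end{align}

The vector $w=\nabla q(x(z))$ is orthogonal to $[\fk_\C,\zeta]$, and this space contains $\zeta$. So $[w,\zeta]=0$ and $w\in W$. Differentiating $q(x(z))=0$ and using (\ref{lim}), we find $B(w,\cdot)=0$. These properties persist if we add a multiple of $\zeta$ to $w$. By (\ref{span}) we may therefore assume that $w=A(u)_\fp=v_1+iv_2$, with $v_j=A(u_j)_\fp\in W$. Then (\ref{psh}) gives
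\[
B(v_1,v_1)=B(iv_2,iv_2)\geq-B(v_2,v_2).
\]
By (\ref{lin}), the real part of
\[
2\sum_{j=1}^2\la A(u_j)_\fp,[\zeta,A(u_j)_\fk]\ra=\la A(u)_\fp,[\zeta,A(\bar u)_\fk]\ra+\la A(\bar u)_\fp,[\zeta,A(u)_\fk]\ra
\]
is thus at most $0$. The first term on the right vanishes because $[w,\zeta]=0$. Hence
\begin{align}\label{Levi}
\re\la[A(\bar u)_\fp,\zeta],A(u)_\fk\ra\leq0 .
\end{align}

Write $m=m(u)=m(\bar u)$. By (\ref{zeta}), (\ref{Au}) and the Leibniz rule for $\ad u$,
\[
0=[A(u)_\fp,\zeta]=[u,\xi]-i[u,y]+O(\varepsilon m).
\]
In particular $m\leq3|[u,\xi]|$. Taking the conjugate of this relation, we also get
\[
[A(\bar u)_\fp,\zeta]=[\bar u,\xi]-i[\bar u,y]+O(\varepsilon m)=2[\bar u,\xi]+O(\varepsilon m).
\]
So the left side of (\ref{Levi}) equals
\[
2\la\bar u,[\xi,Ju]\ra+O(\varepsilon m^2)=2\la\bar u,|\ad\xi|\,u\ra+O(\varepsilon m^2).
\]
The main term is at least $cm^2$, with $c>0$ depending only on $\xi$. For small $\varepsilon$ this forces $m=0$. Then $u$ commutes with $\xi$ and $Y$, so $w=u$ commutes with $\zeta$ and $\bar\zeta$. This proves (\ref{grad}).

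Now let $v\in(\C\zeta+\fl_\zeta)^\perp$. By (\ref{grad}), $\mathcal{I}$ is stable under the derivative $\partial_v$. If $q\in\mathcal{I}$ is homogeneous of degree $d$, then the constant $\partial_v^dq=d!\,q(v)$ lies in $\mathcal{I}$, so $q(v)=0$. The cone $\mathcal{C}$ is defined by homogeneous polynomials invariant under translation by $[\fk_\C,\zeta]$, and these lie in $\mathcal{I}$ by (\ref{lim}). Hence $v\in\mathcal{C}$. We have shown that
\[
(\C\zeta+\fl_\zeta)^\perp\subset C_\zeta(\Ch(f))\subset C_\zeta(\mathcal{N}),
\]
which contradicts Proposition \ref{cone}.
\end{proof}

\section{Proof of Theorem \ref{Main1}}\label{s4}

By Lemma \ref{nilp}, $f$ is $Z(\fg)$-finite, so only the growth is in question. We may assume that $\Gamma$ is not cocompact. By Margulis' theorem \cite{Mar}, its image in the adjoint group is arithmetic for some $\mathbb{Q}$-structure. Let $N_0M_0A_0$ be the Langlands decomposition of a minimal rational parabolic subgroup. Moderate growth does not depend on the base point, and the $\mathbb{Q}$-structure may be conjugated together with $\Gamma$, so we may assume that the Lie algebra of $A_0$ lies in $\fp$.

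For $x\in X$, define $a(x)$ in this Lie algebra by $x\in N_0M_0e^{a(x)}o$. Then $a(px)=a(po)+a(x)$ for $p\in N_0M_0A_0$. For a dominant unit vector $\xi$ we have $b_\xi(x)=\la\xi,a(x)\ra$. Put $d(x):=\mathrm{dist}(x,\Gamma o)$. Reduction theory \cite{B} gives a finite set $\Xi$ of rational elements and a constant $c$ with the following properties.
\begin{enumerate}
\item Every $x\in X$ can be written as $\gamma\sigma po$ with $\gamma\in\Gamma$, $\sigma\in\Xi$ and $p\in N_0M_0A_0$, where $|a(po)-s\xi|\leq c$ for some $s\geq0$ and some dominant unit vector $\xi$.
\item We have $d(\sigma x)\leq|a(x)|+c$ for all $x\in X$ and $\sigma\in\Xi$.
\item We have $b_\xi\leq c$ on $\sigma^{-1}\Gamma o$ for all $\sigma\in\Xi$ and all dominant unit vectors $\xi$.
\end{enumerate}
Indeed, (1) is the covering by Siegel sets, and (2) holds because $\sigma^{-1}\Gamma\sigma\cap N_0M_0$ is cocompact in $N_0M_0$. For (3) it suffices to take $\xi$ on an edge of the chamber. Then $b_\xi(go)$ is a negative multiple of $\log|g^{-1}v|$, up to an additive constant, for a rational highest weight vector $v$. The orbit $\Gamma\sigma v$ lies in a lattice, so it is bounded away from $0$.

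Put $L=4c+2$. A compact set on which $b_\xi<-L$ has the same property for all nearby $\xi$. So finitely many of the sets $Q$ in Theorem \ref{Hartogs}, and one constant $C\geq1$, serve for all dominant unit vectors.

Let $F\in\mathcal{S}$ be the $\Gamma$-invariant function whose value at $g$ is the evaluation of the $K$-translates of $f$ at $g$. Let $x=\gamma\sigma po$ be as in (1). By (2) and (3), $|d(x)-s|\leq2c$. Theorem \ref{Hartogs}, applied to a left translate of $F$, gives
\[
|F|(x)\leq C\sup_{x'\in Q}|F|(\sigma px').
\]
If $d(x)$ is large, then for $x'\in Q$ we have
\[
d(\sigma px')\leq|s\xi+a(x')|+2c\leq s+b_\xi(x')+\frac{|a(x')|^2}{2s}+2c\leq s-L+1+2c\leq d(x)-1 .
\]
Hence the finite quantity $M(T):=\sup\{|F|(x)\mid d(x)\leq T\}$ satisfies $M(T)\leq CM(T-1)$ for all large $T$. So $M(T)=O(C^T)$, and $f$ has moderate growth. This proves Theorem \ref{Main1}.

\begin{proof}[Proof of Corollary \ref{Cor}]
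The span of the operators in (\ref{poly}) is $K$-stable, so they lie in $I_f$. Their principal symbols include $\la[x^+,x^-],A\ra^r$ for every $A$. So $[x^+,x^-]=0$, and hence $x^{[3]}=0$, on $\Ch(f)$. By Theorem \ref{Main1}, $f$ has moderate growth. The same symbols show that the universal module with the given generating $K$-type and the relations (\ref{poly}) has a nilpotent associated variety. So one ideal of finite codimension in $Z(\fg)$ kills all these $f$, and Harish-Chandra's finiteness theorem \cite{HC} applies.
\end{proof}

\section{Proof of Theorem \ref{Main2}}\label{s5}

Theorem \ref{Main1} shows that (2) implies (1). Let $\mathcal{O}_4$ be the orbit with partition $(4,1^{2n-4})$. It has dimension $6n-4$. By the dominance order, it lies in the closure of every orbit with a block of size at least $4$, and $\overline{\mathcal{O}_4}$ consists of the nilpotent elements of rank at most $3$ (see \cite[Chapter 6]{CM}). A $K_\C$-orbit in $\fp_\C$ has half the dimension of its $G_\C$-orbit \cite{KR}. So the rest of the theorem follows from Theorem \ref{Main1} and the next proposition.

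\begin{prp}\label{example}
There are a lattice $\Gamma$ in the metaplectic group $G$ and a function $P\in C^\infty(\Gamma\backslash G)$ of weight $1/2$, such that $\Ch(P)\subset\overline{\mathcal{O}_4}$ and $P$ does not have moderate growth.
\end{prp}

\begin{proof}
We imitate the Maass--Poincar\'e series of \cite{M}, replacing $q^m$ by a Jacobi theta function. Write a point of the Siegel upper half space as $Z=\left(\begin{smallmatrix}\tau&z\\ {}^tz&\tau'\end{smallmatrix}\right)$ with $\tau'\in\C$, and put
\[
Y=\im Z,\qquad t=t(Z):=\frac{\det Y}{\det\im\tau}=\frac1{(Y^{-1})_{nn}} .
\]
We identify functions of weight $1/2$ with their lifts to $G$, whose absolute value is $\|\phi(Z)\|:=(\det Y)^{1/4}|\phi(Z)|$. Let
\[
\Theta(Z):=\sum_{v\in\Z^n}e^{2\pi i\,{}^tvZv},\qquad \vartheta(Z):=\sum_{v\in\Z^{n-1}\times\{1\}}e^{2\pi i\,{}^tvZv}.
\]
The multiplier of $\Theta$ lifts the principal congruence subgroup of level $4$ to a lattice $\Gamma\subset G$. Let $G^J\subset G$ be the Jacobi group, formed by the elements with last row $(0,\dots,0,1)$. With $E_{nn}$ the matrix unit, we have
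\begin{align}\label{FJ}
2\vartheta(Z)=\int_0^1\Theta(Z+uE_{nn})e^{-2\pi iu}\,du .
\end{align}
So $\vartheta$ is invariant under $\Gamma^J:=\Gamma\cap G^J$.

\medskip
\noindent\emph{The seed.}
We use the metric $\mathrm{tr}(Y^{-1}dZ\,Y^{-1}d\bar Z)$. The gradient of $t$ is $t^2\,\partial/\partial(\im\tau')$, and the Laplace--Beltrami operator $\Delta$ sends $t^s$ to $s(s-n)t^s$. Let $\Delta_{1/2}$ be the scalar Laplacian of weight $1/2$ which kills holomorphic functions. Since $\vartheta$ is holomorphic, for a function $h(t)$ we get
\begin{align*}
-\Delta_{1/2}(\vartheta h)&=\vartheta\cdot\Bigl(\Delta h+2it^2h'\,\frac{\partial}{\partial\tau'}\log\|\vartheta\|^2\Bigr)\\
&=\vartheta\cdot\Bigl(t^2h''+\bigl(\tfrac32-n\bigr)th'-4\pi t^2h'\Bigr).
\end{align*}
For large real $s$, Kummer's equation shows that
\[
\Phi(Z):=\vartheta(Z)\,t^s\,{}_1F_1\bigl(s;\,2s+\tfrac32-n;\,4\pi t\bigr)
\]
is an eigenfunction of $\Delta_{1/2}$.

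\medskip
\noindent\emph{Its characteristic variety.}
Put $K^J=K\cap G^J$, a double cover of $\mathrm{U}(n-1)$. The restriction of $\vartheta$ to $G^J$ is the theta function of the Gaussian in the Schr\"odinger--Weil representation. Under right differentiation it generates the Fock module $\mathcal{F}$. The $K^J$-types of $\mathcal{F}$ have the highest weights $(j+\frac12,\frac12,\dots,\frac12)$, $j\geq0$, each with multiplicity one. Here the conventions are such that $\fp^+$ has highest weight $(2,0,\dots,0)$.

Let $A$ be the one-parameter group of diagonal matrices which rescales $t$ and fixes $\tau$, so that $G=G^JAK$. Let $\mathcal{A}$ be the space of smooth $K$-finite functions $\phi$ on $G$ such that $u\mapsto\phi(ug)$, $u\in G^J$, lies in $\mathcal{F}$ for every $g\in AK$. This is a $(\fg,K)$-module, because the Lie algebras of $G^J$, $A$ and $K$ span $\fg$. Its vectors of weight $1/2$ are the functions $\vartheta\,h(t)$. So $Z(\fg)$ preserves the two-dimensional space of those $\vartheta\,h(t)$ which have the same eigenvalue as $\Phi$. Hence $\Phi$ is $Z(\fg)$-finite, and $\Ch(\Phi)$ consists of nilpotent elements.

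Every $K$-type $(\lambda_1\geq\dots\geq\lambda_n)$ of $\mathcal{A}$ contains a $K^J$-type of $\mathcal{F}$. By the branching rule, $\lambda_{n-1}\geq\frac12$, and $\lambda_3\leq\frac12$ if $n\geq3$. Regard $\fp^\pm$ as spaces of symmetric $n\times n$ matrices. The $3\times3$ minors in $S(\fp^+)$ and the $2\times2$ minors in $S(\fp^-)$ span the $K$-types $(2,2,2,0,\dots,0)$ and $(0,\dots,0,-2,-2)$. After a shift by $(\frac12,\dots,\frac12)$, neither occurs in $\mathcal{A}$. So these minors kill $\Phi$. For $x\in\Ch(\Phi)$, one of $x^+,x^-$ therefore has rank at most $2$ and the other has rank at most $1$. Thus $x$ has rank at most $3$, and $\Ch(\Phi)\subset\overline{\mathcal{O}_4}$.

\medskip
\noindent\emph{The series.}
We put
\[
P:=\sum_{\gamma\in\Gamma^J\backslash\Gamma}\Phi|_{1/2}\gamma .
\]
A coset is determined by the last row $v\in\Z^{2n}$ of $\gamma$, and $1/t(\gamma Z)=q_Z(v)$ for a positive definite quadratic form $q_Z$.

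The function $\Theta$ has moderate growth. If $t(Z')\leq1$ and $0\leq u\leq1$, then the distance from $Z'$ to $Z'+uE_{nn}$ is at most $2\log(1/t(Z'))+O(1)$. So by (\ref{FJ}) there is an $a>0$, independent of $s$, such that
\begin{align}\label{term}
\|\Phi(\gamma Z)\|\ll e^{a\,\mathrm{dist}(Z,o)}q_Z(v)^{2a-s}\qquad\text{whenever }q_Z(v)\geq1 .
\end{align}
We take $s>2a+n$. Then the series converges locally uniformly. Its sum is killed by $I_\Phi$ as a distribution, so it is smooth and $\Ch(P)\subset\Ch(\Phi)$.

Finally let $Z=\mathrm{diag}(i,\dots,i,iT)$ with $T\to\infty$. For every nontrivial coset, one of the first $2n-1$ entries of $v$ is nonzero, so $q_Z(v)\geq\max(1,|v|^2/T)$. By (\ref{term}), these cosets together contribute at most a power of $T$. On the other hand, $\vartheta(Z)\geq e^{-2\pi T}$, and the confluent hypergeometric function grows like a power of $T$ times $e^{4\pi T}$. So $\|P(Z)\|\geq e^{\pi T}$ for large $T$, and $P$ does not have moderate growth.
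\end{proof}

\section{Examples}\label{s6}

Throughout this section $n\geq2$.

\medskip
(1) \emph{Nearly holomorphic forms.} If a power of $\fp^-$ kills $f$, then $\Ch(f)$ lies in one of $\fp^\pm$, where the cube vanishes. So Theorem \ref{Main1} contains the classical Koecher principle, together with its extension to vector valued nearly holomorphic forms.

\medskip
(2) \emph{Maass' wave forms.} For the symplectic group, scalar weight and $r=1$, the system (\ref{poly}) is Maass' matrix differential equation \cite{Ma}, transported to the group. It is satisfied by the real analytic Siegel Eisenstein series, whose Taylor coefficients give solutions of higher depth. By Corollary \ref{Cor}, the growth condition can be omitted from the definition of these forms. This applies in particular to the harmonic Siegel--Maass forms of \cite{BRR}.

\medskip
(3) \emph{Small representations.} The number $\dim\Ch(f)$ is the Gelfand--Kirillov dimension of the module generated by $f$. So a $Z(\fg)$-finite Siegel modular form has moderate growth whenever this dimension is less than $3n-2$. In degree two, this covers every module whose dimension is not the maximal value $4$. In higher degree, Theorem \ref{Main1} also covers modules whose dimension grows quadratically in $n$, namely all those attached to partitions $(3^{2a},2^b,1^c)$.

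\medskip
(4) \emph{Preimages of cusp forms.} Let $f$ be as in Theorem \ref{Main1}, and suppose that $Df$ is a cusp form for some $D\in U(\fg_\C)$. Since $f$ is an automorphic form, it has a cuspidal projection $f_0$, and $Df=Df_0$. In one variable, the lowering operator sends Ono's form \cite{O} to a nonzero multiple of $y^{12}\overline{\Delta(z)}$, where $\Delta(z)$ is the discriminant function, and no cusp form has this image. In higher rank, a smooth analogue of Ono's form must therefore have a characteristic variety on which the cube does not vanish.

\end{document}
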